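\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[mathscr]{eucal}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\Y}{\mathscr{Y}}
\newcommand{\OO}{\mathfrak{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\pa}{\mathfrak{a}}
\newcommand{\pb}{\mathfrak{b}}
\newcommand{\pc}{\mathfrak{c}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\cores}{\mathrm{cor}}

\begin{document}

\begin{center}
\textbf{\Large Surfaces of every degree violating the Hasse principle}
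\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{6mm}

\noindent
\textbf{Abstract.}\quad
We study two families of surfaces in $\mathbb{P}^3$ defined by norm forms.
With the first we show that, over every number field and in every degree $d\geq 3$, there is a smooth surface which has points everywhere locally but no rational point. Its index is $d$ when $d$ is odd and $d/2$ when $d$ is even.
With the second we obtain diagonal counterexamples of every degree $d\geq 3$ over any number field containing $\cos(2\pi/d)$.
The proof for the second family uses two abelian characters, belonging to two different radical extensions, which agree on the compositum.

\section{Introduction}

Let $F$ be a number field with ring of integers $\OO_F$, and let $d\geq 3$ be an integer.
Given a cyclic extension $K=F(\theta)$ of degree $d$ with $\theta$ integral, and constants $\alpha,\beta,c\in F^{*}$, we consider the surface
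\begin{equation}\label{defX}
\X:\quad \N_{K/F}\bigl(x+\theta y+\theta^2(z-cw)\bigr)=zw\,(\alpha z^{d-2}+\beta w^{d-2})
\end{equation}
in $\mathbb{P}^3$. Given $a,b,c\in F^{*}$, we also consider the diagonal surface
\begin{equation}\label{defY}
\Y:\quad x^d-ay^d=a^2bc\,(z^d-bw^d),
\end{equation}
whose two sides come from the norm forms of $F(\sqrt[d]{a})$ and $F(\sqrt[d]{b})$.
The \emph{index} of a variety is the greatest common divisor of the degrees of its closed points. A variety of index greater than $1$ has no rational point. We put
\[
d_0:=d/\gcd(d,2)\geq 2 .
\]

Quadrics satisfy the Hasse principle, while smooth cubic surfaces need not \cite{SD1}, even when they are diagonal \cite{CG}. We ask whether such counterexamples exist in every degree $d\geq 3$. For smooth surfaces the answer is complete.

\begin{theorem}\label{mainX}
For any number field $F$ and any cyclic extension $K=F(\theta)$ of degree $d\geq 3$ with $\theta$ integral, there are $\alpha,\beta,c\in F^{*}$ such that $\X$ is smooth, has a point over every completion of $F$, and has index exactly $d_0$.
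\end{theorem}

Every number field has cyclic extensions of every degree. Hence the Hasse principle fails for smooth surfaces of each degree $d\geq3$ over each number field. The index of a surface of degree $d$ divides $d$, so for odd $d$ the index in Theorem~\ref{mainX} is the largest possible.

For diagonal surfaces we prove the following.

\begin{theorem}\label{mainY}
Let $n>1$ be a divisor of $d_0$, and assume $\cos(2\pi/n)\in F$. Then there are $a,b\in\OO_F$ and a set of principal primes of $F$ of positive density with the following property. Each prime in the set has a generator $c$ for which $\Y$ has a point over every completion of $F$ and has index divisible by $n$.
\end{theorem}

The choices $n=d_0$, $n=3$ and $n=2$ give the next statement.

\begin{corollary}\label{cor}
Diagonal surfaces of degree $d\geq 3$ violating the Hasse principle exist over every number field containing $\cos(2\pi/d)$. If $3\mid d$ or $4\mid d$, they exist over every number field.
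\end{corollary}

For instance, there are diagonal quintic counterexamples over $\Q(\sqrt5)$.
We do not settle the diagonal case over $\Q$ when $d$ is divisible by neither $3$ nor $4$.
Earlier results, which concern special degrees, are recalled at the beginning of \S\ref{secX} and \S\ref{secY}.

The following notation is used throughout.
\begin{center}
\begin{tabular}{ll}
$G_L$ &: the absolute Galois group of a field $L$.\\
$F_v,\ |\cdot|_v$ &: the completion of $F$ at a place $v$, and the absolute value on $\overline{F_v}$.\\
$\nu_L$ &: the normalized valuation of a non-archimedean local field $L$.\\
$\Frob$ &: an arithmetic Frobenius element.\\
$\cores$ &: corestriction of characters.
\end{tabular}
\end{center}

In \S\ref{secfirst} we collect geometric facts on $\X$ and $\Y$ and recall the norm residue symbol.
Theorem~\ref{mainX} is proved in \S\ref{secX}, and a more precise form of Theorem~\ref{mainY} in \S\ref{secY}.
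The characters needed for the latter are constructed in \S\ref{secchar}, and their local symbols are computed in \S\ref{secloc}.

\section{First properties of $\X$ and $\Y$}\label{secfirst}

For $\sigma\in\Gal(K/F)$ write
\[
\xi_\sigma:=x+\theta^{\sigma}y+(\theta^{\sigma})^2(z-cw).
\]
The equation \eqref{defX} then reads $U=V$, where $U=\prod_\sigma\xi_\sigma$ and $V=zw(\alpha z^{d-2}+\beta w^{d-2})$.

\begin{lemma}\label{smooth}
The surface $U=\tau V$ is smooth for all but finitely many $\tau\in F^{*}$.
\end{lemma}

\begin{proof}
By Bertini's theorem it is enough to check smoothness, for $\tau\neq0$, at a point where $U=V=0$.
Say $\xi_\sigma=0$ at this point, and let $p$ be the product of the other factors of $U$. Then $\nabla U=p\,\nabla\xi_\sigma$, whose $x$-component is $p$.

Suppose $\nabla U=\tau\nabla V$. As $V$ does not involve $x$, we get $p=0$, and hence $\nabla V=0$.
The binary form $V$ is separable, so $z=w=0$. But then two of the forms $x+\theta^{\sigma}y$ vanish, which forces $x=y=0$. This is impossible.
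\end{proof}

\begin{lemma}\label{special}
Let $P=[x,y,z,w]$ be a closed point with residue field $E$.
\begin{enumerate}
\item[(i)] If $P\in\X$ and $zw=0$, then $d_0$ divides $[E:F]$.
\item[(ii)] The index of $\X$ divides $d_0$.
\item[(iii)] Assume that $T^d-a$ and $T^d-b$ are irreducible over $F$. If $P\in\Y$ and $x^d=ay^d$, then $d$ divides $[E:F]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Some $\xi_\sigma$ vanishes at $P$, together with its conjugates over $E$. If $[KE:E]\geq3$, a Vandermonde determinant gives $x=y=z-cw=0$. Since $zw=0$, all coordinates would then vanish. Thus $[KE:E]\leq2$, so $[K\cap E:F]$ is $d$ or $d/2$.

(ii) A general line meets $\X$ in a zero-cycle of degree $d$. If $d$ is even, let $K_0\subset K$ be the subfield of degree $d/2$ over $F$. The elements $1,\theta,\theta^2$ are linearly dependent over $K_0$, so $\X$ has a $K_0$-point with $z=0$.

(iii) We also have $z^d=bw^d$. One of $y,w$ is non-zero, so $E$ contains a root of $T^d-a$ or of $T^d-b$.
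\end{proof}

Let $L$ be a local field, $\chi:G_L\to\Z/m\Z$ a continuous character, and $u\in L^{*}$.
We denote by $(\chi,u)_L\in\Z/m\Z$ the value of $\chi$ on the image of $u$ under the local reciprocity map.
This symbol is bilinear, and class field theory \cite[Chapters VI and VII]{CF} gives the following rules.
\begin{enumerate}
\item[(S1)] If $L$ is non-archimedean and $\chi$ is unramified, then $(\chi,u)_L=\nu_L(u)\,\chi(\Frob)$.
\item[(S2)] Let $L'/L$ be finite, $u'\in L'^{*}$, and $\chi'$ a character of $G_{L'}$. Then
\[
(\chi,u')_{L'}=(\chi,\N_{L'/L}u')_L,\qquad (\chi',u)_{L'}=(\cores\,\chi',u)_L .
\]
In particular $(\chi,u)_{L'}=[L':L]\,(\chi,u)_L$.
\item[(S3)] If $E$ is a number field, $\chi$ is a character of $G_E$ and $u\in E^{*}$, then the symbols $(\chi,u)_L$, taken over all completions $L$ of $E$, have sum zero.
\end{enumerate}

We shall also use the following case of Hensel's lemma: if $v$ is finite, $L/F_v$ is finite, and $u\in L$ satisfies $|u-1|_v<|d|_v^2$, then $u\in L^{*d}$.

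\section{The Hasse principle for $\X$}\label{secX}

Swinnerton-Dyer's cubic surface \cite{SD1} equates a norm form of a cyclic cubic field with a product of three linear forms, and Mordell \cite{Mor} gave further examples of this type.
Hirakawa \cite{Hir} extended the construction to infinitely many odd degrees over $\Q$; this is the closest result to Theorem~\ref{mainX} that we know.
For the corresponding problem on plane curves, see Hirakawa and Shimizu \cite{HS}.
The shape of \eqref{defX}, and the use of reciprocity for a ratio of two linear factors, are taken from Swinnerton-Dyer's example.
To treat an arbitrary cyclic extension, we choose the coefficients so that, at each bad prime of local degree at least $3$, all local points lie close to $[0,0,c,1]$.

Let $\delta$ be the discriminant of the minimal polynomial of $\theta$.
By Chebotarev's theorem there is a prime $\pp$ of $F$ which is inert in $K$. Take $\gamma\in\OO_F$ of valuation $1$ at $\pp$.
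Let $\Sigma$ be the set of primes dividing $\gamma\delta$. Let $\Sigma'$ be the set of primes outside $\Sigma$ which divide $d(d-2)$ or have norm at most $d^4$.
By the Chinese remainder theorem there is a non-zero $c\in\OO_F$ such that
\begin{equation}\label{C1}
c/\gamma\in F_{\pp}^{*d},\qquad c\in F_v^{*d}\ \ (v\in\Sigma\setminus\{\pp\}),\qquad |c|_v<1\ \ (v\in\Sigma').
\end{equation}

Next put $\alpha=r^d$ and $\beta=\gamma^{d-1}s^d$, where $r,s\in\OO_F$ are units outside $\Sigma$.
The valuations of $r$ and $s$ at the primes of $\Sigma$ can be any positive multiples of the class number of $F$. We may therefore arrange that
\begin{gather}
\max(|\alpha|_v,|\beta|_v)<|d^2\delta c|_v^{\,d}\qquad(v\in\Sigma),\label{C2}\\
|c^{d-2}\alpha|_{\pp}<|d^2\beta|_{\pp},\qquad |\beta|_v<|d^2c^{d-2}\alpha|_v\quad(v\in\Sigma\setminus\{\pp\}).\label{C3}
\end{gather}
These conditions persist when $r$ and $s$ are both multiplied by the same positive power of $\gamma$. By Lemma~\ref{smooth} we may thus assume that $\X$ is smooth.

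\begin{lemma}\label{ELS}
We have $\X(F_v)\neq\emptyset$ for every place $v$ of $F$.
\end{lemma}

\begin{proof}
If $v$ is archimedean, then $1,\theta,\theta^2$ are linearly dependent over $F_v$ in a completion of $K$ above $v$. This gives a point with $z=0$.

For finite $v$, put $C:=c(\alpha c^{d-2}+\beta)$. The plane $z=cw$ cuts $\X$ in the curve
\begin{equation}\label{curve}
\N_{K/F}(x+\theta y)=Cw^d .
\end{equation}
We have
\[
C=c^{d-1}r^d\Bigl(1+\frac{\beta}{\alpha c^{d-2}}\Bigr)=\frac{c}{\gamma}\,(\gamma s)^d\Bigl(1+\frac{\alpha c^{d-2}}{\beta}\Bigr).
\]
For $v\in\Sigma$, conditions \eqref{C1} and \eqref{C3} show that $C\in F_v^{*d}$. Hence \eqref{curve} has an $F_v$-point with $y=0$.

Suppose $v\notin\Sigma$ and $v\nmid C$. Then $v\nmid c$, so $v\notin\Sigma'$. The reduction of \eqref{curve} is a smooth plane curve of degree $d$ over a field with more than $d^4$ elements. It has a rational point by Weil's bound, and this point lifts.

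Finally suppose $v\notin\Sigma$ and $v\mid C$. Setting $x=y=0$ and $w=1$ in \eqref{defX}, we are led to the polynomial
\[
z(\alpha z^{d-2}+\beta)-\N_{K/F}(\theta)^2(z-c)^d .
\]
At $z=c$ it has value $C$ and derivative $(d-1)\alpha c^{d-2}+\beta$.
If $v\mid c$, the derivative is congruent to $\beta$ modulo $v$.
If $v\nmid c$, then $v\notin\Sigma'$ and $\alpha c^{d-2}\equiv-\beta$, so the derivative is congruent to $-(d-2)\beta$.
In both cases it is a unit, and Hensel's lemma gives a root in $F_v$.
\end{proof}

Fix an isomorphism $\chi:\Gal(K/F)\to\Z/d\Z$, regarded as a character of $G_F$.

\begin{lemma}\label{invX}
Let $L/F_v$ be a finite extension, and let $[x,y,z,w]\in\X(L)$ satisfy $zw\neq0$. Then
\[
2\,(\chi,z/w)_L=
\begin{cases}
2\,[L:F_{\pp}]\,\chi(\Frob_{\pp})&\text{if }v=\pp,\\
0&\text{if }v\neq\pp .
\end{cases}
\]
\end{lemma}

\begin{proof}
Let $f=[KL:L]$, which is the order of $\chi$ on $G_L$. For archimedean $v$ we have $f\leq2$, and there is nothing to prove. For finite $v$, scale the coordinates so that they are integral and one of them is a unit.

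Assume first that $v\notin\Sigma$. Then $\alpha,\beta,\delta$ are units and $\chi$ is unramified at $v$. We may suppose $f>1$.
If $z$ and $w$ were both non-units, then $\N_{K/F}(x+\theta y)$ would be a non-unit. The minimal polynomial of $\theta$ would have a simple root in the residue field of $L$, giving $f=1$.
So at most one of $z,w$ is a non-unit. If one of them is, then $\alpha z^{d-2}+\beta w^{d-2}$ is a unit, and $\pm\nu_L(z/w)$ is the valuation of the left side of \eqref{defX}. That side is a norm from $KL$. In all cases $f\mid\nu_L(z/w)$, and (S1) gives $(\chi,z/w)_L=0$.

Assume now that $v\in\Sigma$. By \eqref{C1}, (S1) and (S2), it suffices to show
\[
2\,(\chi,z/w)_L=2\,(\chi,c)_L .
\]
Both sides vanish if $f\leq2$, so let $f\geq3$. Put $\varepsilon=\max(|\alpha|_v,|\beta|_v)$.
The equation \eqref{defX} gives $\prod_\sigma|\xi_\sigma|_v\leq\varepsilon$, so some factor satisfies $|\xi_\sigma|_v\leq\varepsilon^{1/d}$.
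Applying $\Gal(KL/L)$, we see that at least three factors satisfy this inequality.
Regard them as linear forms in $x$, $y$ and $z-cw$. Their coefficients are integral, and their determinant divides $\delta$. By Cramer's rule and \eqref{C2},
\[
\max(|x|_v,\,|y|_v,\,|z-cw|_v)\leq\varepsilon^{1/d}/|\delta|_v<|d^2c|_v\leq1 .
\]
Hence $w$ is a unit and $|z/(cw)-1|_v<|d|_v^2$. Thus $z/(cw)\in L^{*d}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainX}]
The surface $\X$ chosen above is smooth, and it has points everywhere locally by Lemma~\ref{ELS}.
Let $P$ be a closed point with residue field $E$ and $zw\neq0$.
Apply (S3) to $\chi$ and $z/w\in E^{*}$. By Lemma~\ref{invX},
\[
2\,[E:F]\,\chi(\Frob_{\pp})=0\quad\text{in }\Z/d\Z .
\]
Since $\pp$ is inert, $\chi(\Frob_{\pp})$ generates $\Z/d\Z$. Hence $d_0\mid[E:F]$.
Together with Lemma~\ref{special}\,(i) and (ii), this shows that the index is $d_0$.
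\end{proof}

\begin{example}
Take $F=\Q$, $d=5$ and $\theta=2\cos(2\pi/11)$, so that $\delta=11^4$. The prime $2$ is inert, and we take $\gamma=2$ and $\Sigma=\{2,11\}$. Put
\[
c=2\cdot3\cdot5^2\cdot31\cdot41\cdot61\cdot71\cdot101\equiv1\pmod{11},
\]
\[
\alpha=2^{10+5m}\,11^{25},\qquad\beta=2^{9+5m}\,11^{30}\qquad(m\geq0).
\]
All the conditions at $2$ and $11$ hold.

The set $\Sigma'$ was used only in Lemma~\ref{ELS}, and here the primes dividing $c$ suffice. Indeed, for a prime $q\nmid 22C$, the curve \eqref{curve} has a point modulo $q$ in each of the possible cases: if $q\not\equiv1\pmod5$, because $C$ is a fifth power; if $q=131$, because $131$ splits in $K$; and if $q\geq151$, by Weil's bound.
For all but finitely many $m$ we thus obtain a smooth quintic surface of index $5$ with points everywhere locally.
\end{example}

\section{The Hasse principle for diagonal surfaces}\label{secY}

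Cassels and Guy \cite{CG} showed that $5x^3+12y^3+9z^3+10w^3=0$ violates the Hasse principle, using ideal classes in a compositum of two pure cubic fields.
Colliot-Th\'el\`ene, Kanevsky and Sansuc \cite{CKS} explained such examples by the Brauer--Manin obstruction.
Diagonal quartic surfaces were treated by Swinnerton-Dyer \cite{SD2} and Bright \cite{Br}, and the cohomology and Brauer groups of diagonal surfaces of arbitrary degree were studied by Gvirtz and Skorobogatov \cite{GS}.
We know of no earlier diagonal counterexample of degree prime to $6$.
Like Cassels and Guy, we factor the two sides of the equation in two radical extensions and compare the results in the compositum.

From now on $n>1$ divides $d_0$, and $\cos(2\pi/n)\in F$. The first assumption gives
\begin{equation}\label{sum}
d\equiv d(d-1)/2\equiv0\pmod n .
\end{equation}
Let $\zeta$ be a primitive $d$-th root of unity. Let $F_1/F$ be the Galois extension generated by all $d$-th roots of $-1$, of $\zeta$, and of $1-\zeta^i$ for $0<i<d$.
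Let $\Sigma_0$ consist of the archimedean places, the primes dividing $d$, and the primes of norm at most $d^4$.

For a finite set $S$ of places, let $R_S$ be a ray class field with sufficiently large modulus supported on $S$. Every prime outside $S$ which splits completely in $R_S$ then has a generator lying in $F_v^{*d}$ for all $v\in S$. We call such a generator \emph{$S$-normalized}.
Using Chebotarev's theorem, we choose $a$ and $b$ in turn.
\begin{list}{$\diamond$}{}
\item $\pa\notin\Sigma_0$ is a prime which splits completely in $F_1R_{\Sigma_0}$, and $a$ is a $\Sigma_0$-normalized generator of $\pa$.
\item $\pb\notin\Sigma_0\cup\{\pa\}$ is a prime which splits completely in $F_1(\sqrt[d]{a})R_{\Sigma_0\cup\{\pa\}}$, and $b$ is a $(\Sigma_0\cup\{\pa\})$-normalized generator of $\pb$.
\end{list}

Fix $\rho,\eta\in\overline{F}$ with $\rho^d=a$ and $\eta^d=b$. For $i,j\in\Z/d\Z$ put $\rho_i=\zeta^i\rho$ and $\eta_j=\zeta^j\eta$, and let $M=F(\zeta,\rho,\eta)$.
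The polynomials $T^d-a$ and $T^d-b$ are Eisenstein, hence irreducible.
The next proposition is proved in \S\ref{secchar}.

\begin{proposition}\label{chars}
There are continuous characters
\[
f_i:G_{F(\rho_i)}\to\Z/n\Z,\qquad f'_j:G_{F(\eta_j)}\to\Z/n\Z\qquad(i,j\in\Z/d\Z)
\]
with the following properties.
\begin{enumerate}
\item[(i)] If $g\in G_F$ and $g\rho_i=\rho_{i'}$, then $f_{i'}(ghg^{-1})=f_i(h)$ for all $h\in G_{F(\rho_i)}$. The same holds for the $f'_j$.
\item[(ii)] $f_i=f'_j$ on $G_{F(\rho_i,\eta_j)}$, for all $i$ and $j$.
\item[(iii)] The corestrictions of $f_0$ and $f'_0$ to $G_F$ are zero.
\item[(iv)] There is a commutator $g_0$ of $G_F$ such that $g_0\in G_M$ and $f_0(g_0)=1$.
\end{enumerate}
\end{proposition}

By (i) and (ii), all these characters have the same restriction to $G_M$, and this restriction is invariant under conjugation by $G_F$.

For each place $v$ fix an embedding $\overline{F}\subset\overline{F_v}$. Let $L/F_v$ be a finite extension inside $\overline{F_v}$, and let $P=[x,y,z,w]\in\Y(L)$ satisfy $x^d\neq ay^d$. Define
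\begin{equation}\label{defI}
I_L(P):=\sum_i(f_i,\,x-\rho_iy)_{L(\rho_i)}-\sum_j(f'_j,\,z-\eta_jw)_{L(\eta_j)} ,
\end{equation}
where $\rho_i$ and $\eta_j$ run over representatives of the $G_L$-orbits on the roots.
By (i), the choice of representatives does not matter.
By (iii), (S2) and the double coset formula, the first sum is unchanged when $(x,y)$ is multiplied by an element of $L^{*}$. The same is true of the second sum and $(z,w)$. In particular $I_L(P)$ is well defined.

These local invariants turn out not to depend on $P$. The precise statement, proved in \S\ref{secloc}, is as follows.

\begin{proposition}\label{local}
There are a finite set $S\supset\Sigma_0\cup\{\pa,\pb\}$ of places, outside which $f_0$ is unramified, and characters $\psi_v:G_{F_v}\to\Z/n\Z$ for $v\in S$, with the following property.
Let $\pc\notin S$ be a prime which splits completely in $MR_S$, and let $c$ be an $S$-normalized generator of $\pc$. Then, for all $L/F_v$ and $P$ as above,
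\[
I_L(P)=
\begin{cases}
[L:F_v]\,(\psi_v,a^2b)_{F_v}&\text{if }v\in S,\\
[L:F_v]\,f_0(\Frob_{\pc})&\text{if }v=\pc,\\
0&\text{otherwise.}
\end{cases}
\]
\end{proposition}

\begin{theorem}\label{precise}
For $\pc$ and $c$ as in Proposition~\ref{local}, put
\[
\iota(\pc):=f_0(\Frob_{\pc})+\sum_{v\in S}(\psi_v,a^2b)_{F_v}\in\Z/n\Z .
\]
Then $\Y$ has a point over every completion of $F$, and the order of $\iota(\pc)$ divides the index of $\Y$.
Moreover $\iota(\pc)$ is equidistributed in $\Z/n\Z$ as $\pc$ runs over the primes splitting completely in $MR_S$.
\end{theorem}

\begin{proof}
For $v\in\Sigma_0\cup\{\pb,\pc\}$ we have $a\in F_v^{*d}$, so $\Y$ has an $F_v$-point with $z=w=0$.
For $v=\pa$ we have $b\in F_v^{*d}$, so there is a point with $x=y=0$.
At every other prime, the plane section $w=0$ has smooth reduction over a field with more than $d^4$ elements. Weil's bound and Hensel's lemma then give a point.

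Let $P$ be a closed point of $\Y$ with residue field $E$. We claim that $[E:F]\,\iota(\pc)=0$.
If $x^d=ay^d$, this follows from Lemma~\ref{special}\,(iii).
Otherwise $x-\rho y$ is invertible in $F(\rho)\otimes_FE$, and $z-\eta w$ is invertible in $F(\eta)\otimes_FE$.
Apply (S3) to $f_0$ and $x-\rho y$ in each field factor of the first algebra, and to $f'_0$ and $z-\eta w$ in each field factor of the second.
By Proposition~\ref{chars}\,(i), the local terms are those occurring in \eqref{defI}.
Hence $\sum_LI_L(P)=0$, where $L$ runs over the completions of $E$.
By Proposition~\ref{local}, this sum is $[E:F]\,\iota(\pc)$.

Since $R_S/F$ is abelian, the commutator $g_0$ lies in $G_{MR_S}$. So $f_0$ maps $G_{MR_S}$ onto $\Z/n\Z$.
This restriction is invariant under conjugation. It therefore cuts out a Galois extension of $F$ whose group over $MR_S$ is central and isomorphic to $\Z/n\Z$.
By Chebotarev's theorem, $f_0(\Frob_{\pc})$ is equidistributed. The other terms of $\iota(\pc)$ do not depend on $\pc$.
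\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainY}]
Take the primes $\pc$ of Theorem~\ref{precise} for which $\iota(\pc)$ generates $\Z/n\Z$.
\end{proof}

\begin{remark}
By Theorem~\ref{precise}, the Hasse principle fails for a proportion at least $1-1/n$ of the primes $\pc$ splitting completely in $MR_S$.
The surfaces of Theorem~\ref{mainY} remain counterexamples over every finite extension of $F$ whose degree is not divisible by $n$. The same holds in Theorem~\ref{mainX}, with $d_0$ in place of $n$.
\end{remark}

\section{Construction of the characters $f_i$ and $f'_j$}\label{secchar}

The characters come from a central extension of Heisenberg type. For $n=2$ it is the dihedral extension which defines R\'edei's triple symbol \cite{Re}.

Define functions $\kappa,A,B:G_F\to\Z/d\Z$ by
\[
g\zeta=\zeta^{\kappa(g)},\qquad g\rho=\zeta^{A(g)}\rho,\qquad g\eta=\zeta^{B(g)}\eta .
\]
Then $\kappa$ is multiplicative, and
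\[
A(gh)=A(g)+\kappa(g)A(h),\qquad B(gh)=B(g)+\kappa(g)B(h).
\]
The element $g$ sends $\rho_i$ to $\rho_{g\cdot i}$ and $\eta_j$ to $\eta_{g*j}$, where
\[
g\cdot i=A(g)+\kappa(g)i,\qquad g*j=B(g)+\kappa(g)j .
\]
In the formulas below, all these quantities are reduced modulo $n$.
The assumption $\cos(2\pi/n)\in F$ means that $\kappa\equiv\pm1\pmod n$. Thus $\kappa^2=1$, and the Galois module $\mu_n\otimes\mu_n$ is the trivial module $\Z/n\Z$.

\begin{lemma}\label{cochain}
There is a continuous function $\varphi:G_F\to\Z/n\Z$ such that
\begin{equation}\label{phi}
\varphi(gh)=\varphi(g)+\varphi(h)+\kappa(g)A(g)B(h).
\end{equation}
\end{lemma}

\begin{proof}
The last term of \eqref{phi} is a $2$-cocycle representing the cup product of the Kummer classes of $a$ and $b$ in $H^2(F,\Z/n\Z)$. We must show that this class is zero.

It vanishes at each $v\in\Sigma_0\cup\{\pa,\pb\}$, because one of $a,b$ lies in $F_v^{*d}$.
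At any other place the cocycle is inflated from the unramified quotient $\widehat{\Z}$ of $G_{F_v}$, and $H^2(\widehat{\Z},\Z/n\Z)=0$. So the class is everywhere locally trivial.

By Poitou--Tate duality \cite[\S8.6]{NSW}, the group of such classes is dual to the kernel of
\[
F^{*}/F^{*n}\longrightarrow\prod_vF_v^{*}/F_v^{*n}.
\]
By the Grunwald--Wang theorem \cite[\S9.1]{NSW}, this kernel is trivial whenever $F(\mu_n)/F$ is cyclic. Here $[F(\mu_n):F]\leq2$, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{chars}]
For $g\in G_F$ and $i,j\in\Z/d\Z$, set
\[
\lambda(g,i)=\varphi(g)-(g\cdot i)B(g),\qquad \lambda'(g,j)=\varphi(g)+j\kappa(g)A(g).
\]
We claim that
\begin{equation}\label{cocycle}
\lambda(gh,i)=\lambda(g,h\cdot i)+\lambda(h,i),\qquad \lambda'(gh,j)=\lambda'(g,h*j)+\lambda'(h,j).
\end{equation}
By \eqref{phi}, the two sides of the first identity differ by
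\[
B(h)\bigl\{\kappa(g)\bigl(A(g)-gh\cdot i\bigr)+h\cdot i\bigr\}=B(h)\bigl(1-\kappa(g)^2\bigr)(h\cdot i)=0 .
\]
Using $\kappa(g)^2=1$ again, we find that both sides of the second identity equal
\[
\varphi(g)+\varphi(h)+\kappa(g)A(g)\bigl(B(h)+\kappa(h)j\bigr)+j\kappa(h)A(h).
\]
This proves \eqref{cocycle}.

Let $f_i$ be the restriction of $\lambda(\,\cdot\,,i)$ to the stabilizer of $\rho_i$, and $f'_j$ the restriction of $\lambda'(\,\cdot\,,j)$ to the stabilizer of $\eta_j$. Explicitly,
\begin{equation}\label{explicit}
f_i=\varphi-iB,\qquad f'_j=\varphi+j\kappa A .
\end{equation}
By \eqref{cocycle} these are homomorphisms.

(i) Let $h$ fix $\rho_i$, and put $i'=g\cdot i$. Applying \eqref{cocycle} to both sides of $(ghg^{-1})g=gh$ gives
\[
f_{i'}(ghg^{-1})+\lambda(g,i)=\lambda(g,i)+f_i(h).
\]
The argument for $f'_j$ is the same.

(ii) On $G_{F(\rho_i,\eta_j)}$ we have $A=(1-\kappa)i$ and $B=(1-\kappa)j$. Hence
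\[
f'_j-f_i=j\kappa A+iB=ij(1-\kappa^2)=0 .
\]

(iii) By the formula for the transfer and (i), $(\cores f_0)(g)$ is the sum of the values $f_i(g^{l})$ over the orbits of $g$ on the roots. Here $\rho_i$ is a point of the orbit and $l$ is its length.
By \eqref{cocycle} and \eqref{sum}, this sum is
\[
\sum_{i\in\Z/d\Z}\lambda(g,i)=d\,\varphi(g)-\frac{d(d-1)}{2}B(g)=0 .
\]
In the same way $(\cores f'_0)(g)=\sum_j\lambda'(g,j)=0$.

(iv) The prime $\pa$ is unramified in $F(\zeta,\eta)$, so $T^d-a$ remains Eisenstein over that field. Likewise $T^d-b$ remains Eisenstein over $F(\zeta,\rho)$.
Hence there are $g_1,g_2\in G_{F(\zeta)}$ with
\[
A(g_1)=B(g_2)=1,\qquad A(g_2)=B(g_1)=0 .
\]
Put $g_0=g_1g_2g_1^{-1}g_2^{-1}$. This element fixes $M$, since $M/F(\zeta)$ is abelian.
Applying \eqref{phi} to $g_1g_2=g_0g_2g_1$ gives
\[
\varphi(g_1)+\varphi(g_2)+1=\varphi(g_0)+\varphi(g_2)+\varphi(g_1).
\]
Thus $f_0(g_0)=\varphi(g_0)=1$.
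\end{proof}

\section{Local calculations}\label{secloc}

We first define the characters $\psi_v$ of $G_{F_v}$. They do not depend on $c$.
\begin{list}{$\diamond$}{}
\item If $v\in\Sigma_0$, then $F_v$ contains some $\rho_{i_0}$ and some $\eta_{j_0}$. We let $\psi_v$ be the common restriction of $f_{i_0}$ and $f'_{j_0}$ to $G_{F_v}$.
\item If $v=\pa$, then $\kappa=1$ and $B=0$ on $G_{F_v}$. If $v=\pb$, then $\kappa=1$ and $A=0$ on $G_{F_v}$. In both cases $\varphi$ restricts to a character of $G_{F_v}$ by \eqref{phi}, and we call it $\psi_v$.
\item At any other $v$, the functions $\kappa,A,B$ factor through the unramified quotient $\widehat{\Z}$. As in Lemma~\ref{cochain}, the equation \eqref{phi} on $G_{F_v}$ has a solution $\varphi_v$ which factors through $\widehat{\Z}$. Then $\psi_v:=\varphi-\varphi_v$ is a character.
\end{list}
The function $\varphi$ factors through a finite Galois group. So there is a finite set $S\supset\Sigma_0\cup\{\pa,\pb\}$ outside which $\varphi$ and $f_0$ are unramified. For $v\notin S$ we take $\varphi_v=\varphi$, so that $\psi_v=0$.

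Now let $\pc$ and $c$ be as in Proposition~\ref{local}. Let $L/F_v$ be finite, and let $P\in\Y(L)$ satisfy $x^d\neq ay^d$.
For any character $\psi:G_L\to\Z/n\Z$, the rule (S2) and the equation \eqref{defY} give
\begin{equation}\label{constant}
\sum_i(\psi,x-\rho_iy)_{L(\rho_i)}-\sum_j(\psi,z-\eta_jw)_{L(\eta_j)}=(\psi,a^2bc)_L ,
\end{equation}
where the sums are taken as in \eqref{defI}.

\begin{lemma}\label{split}
If $v\in\Sigma_0$, then $I_L(P)=(\psi_v,a^2bc)_L$. If $v=\pc$, then $I_L(P)=[L:F_v]\,f_0(\Frob_{\pc})$.
\end{lemma}

\begin{proof}
In both cases $F_v$ contains roots $\rho_{i_0}$ and $\eta_{j_0}$. Let $\psi$ be the common restriction of $f_{i_0}$ and $f'_{j_0}$ to $G_{F_v}$.
By Proposition~\ref{chars}\,(ii), we have $f_i=f'_{j_0}=\psi$ on $G_{L(\rho_i)}$ and $f'_j=f_{i_0}=\psi$ on $G_{L(\eta_j)}$.
Hence $I_L(P)=(\psi,a^2bc)_L$ by \eqref{constant}.

For $v\in\Sigma_0$ we have $\psi=\psi_v$. For $v=\pc$, the character $\psi$ is the restriction of $f_0$ and is unramified, while $a^2bc$ is a uniformizer of $F_v$. Now use (S1) and (S2).
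\end{proof}

The next lemma is where we use that $x-\rho y$ and $z-\eta w$ are linear in $\rho$ and $\eta$.

\begin{lemma}\label{good}
If $v\notin\Sigma_0\cup\{\pa,\pb,\pc\}$, then $I_L(P)=(\psi_v,a^2bc)_L$.
\end{lemma}

\begin{proof}
By \eqref{explicit}, the local characters $h_i=f_i-\psi_v$ and $h'_j=f'_j-\psi_v$ are unramified.
In view of \eqref{constant}, we must show that
\[
J:=\sum_i(h_i,x-\rho_iy)_{L(\rho_i)}\qquad\text{and}\qquad J':=\sum_j(h'_j,z-\eta_jw)_{L(\eta_j)}
\]
are equal.

Since $d\psi_v=0$, these sums have the same invariance under scaling as the two sums in \eqref{defI}.
Scale the pairs $(x,y)$ and $(z,w)$ separately, so that each is integral and contains a unit. Put
\[
m=\nu_L(x^d-ay^d),\qquad m'=\nu_L(z^d-bw^d).
\]
The equation \eqref{defY} now holds up to a factor in $L^{*d}$, and $a^2bc$ is a unit. Hence $m\equiv m'\pmod d$.

If $m=0$, every $x-\rho_iy$ is a unit, and $J=0$.
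If $m>0$, then $y$ is a unit. Since $T^d-a$ has separable reduction, $x/y$ is congruent to exactly one root $\rho_{i_0}$, and this root lies in $L$.
The factor $x-\rho_{i_0}y$ has valuation $m$, and all other factors are units. So $J=m\,h_{i_0}(\Frob)$ by (S1).
In the same way, $J'=0$ if $m'=0$, and $J'=m'\,h'_{j_0}(\Frob)$ for some root $\eta_{j_0}\in L$ if $m'>0$.

Thus $J=J'=0$ when $d\mid m$. When $d\nmid m$, both $m$ and $m'$ are positive, and $h_{i_0}=h'_{j_0}$ on $G_L$ by Proposition~\ref{chars}\,(ii). So $J=J'$ in this case too.
\end{proof}

The factor $a^2b$ was put into \eqref{defY} for the sake of the last lemma.

\begin{lemma}\label{ramified}
If $v\in\{\pa,\pb\}$, then $I_L(P)=(\psi_v,a^2bc)_L$.
\end{lemma}

\begin{proof}
Let $e$ be the ramification index of $L/F_v$. Since $v$ splits completely in $F_1$, the element $-1$ and all non-zero differences $\zeta^i-\zeta^j$ are $d$-th powers in $F_v$. Since $v\nmid d$, all principal units of $L$ are $d$-th powers.

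Let $v=\pa$. Then all $\eta_j$ lie in $L$, and $A$ is a character of $G_L$ with values in $\Z/n\Z$ which cuts out $L(\sqrt[n]{a})$.
By \eqref{explicit} we have $f_i=\psi_v$ and $f'_j=\psi_v+jA$ locally. By \eqref{constant}, it remains to show that
\[
J:=\sum_{j\in\Z/d\Z}j\,(A,z-\eta_jw)_L
\]
is zero.

The character $A$ vanishes on each $G_{L(\rho_i)}$. By (S2), it therefore pairs to zero with all norms from $F(\rho)\otimes_FL$, in particular with $x^d-ay^d$ and with $-a$.
As $-1$, $b$ and $c$ are $d$-th powers in $F_v$, the equation \eqref{defY} gives
\begin{equation}\label{norm}
(A,z^d-bw^d)_L=0 .
\end{equation}
Scale the coordinates of $P$ so that $(z,w)$ is integral and contains a unit. There are two cases.

Suppose that some $z-\eta_{j_0}w$ is a non-unit. Then $w$ is a unit. For $j\neq j_0$, the element $z-\eta_jw$ is the product of $\eta w(\zeta^{j_0}-\zeta^j)$ and a principal unit, so it lies in $\eta w\,L^{*d}$. Therefore
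\[
J=j_0\,(A,z^d-bw^d)_L+\sum_{j\neq j_0}(j-j_0)\,(A,\eta w)_L=0
\]
by \eqref{norm} and \eqref{sum}.

Suppose instead that all $z-\eta_jw$ are units. Then $\nu_L(x^d-ay^d)=2e$.
If $d\nmid e$, the terms $x^d$ and $ay^d$ have different valuations, so $2e$ is congruent to $0$ or to $e$ modulo $d$. The latter would give $d\mid e$.
In all cases, then, $d\mid2e$. It follows that $d_0\mid e$, and so $n\mid e$.
Hence $L(\sqrt[n]{a})/L$ is unramified, and $J=0$ by (S1).

Now let $v=\pb$. All $\rho_i$ lie in $L$, and locally $f_i=\psi_v-iB$ and $f'_j=\psi_v$. We must show that
\[
\sum_{i\in\Z/d\Z}i\,(B,x-\rho_iy)_L=0 .
\]
The character $B$ pairs to zero with $z^d-bw^d$ and with $-b$, while $-1$, $a$ and $c$ are $d$-th powers. So $(B,x^d-ay^d)_L=0$.
Scale $P$ so that $(x,y)$ is integral and contains a unit. If some $x-\rho_iy$ is a non-unit, the computation in the first case above applies with $B$, $x$, $y$, $\rho$ in place of $A$, $z$, $w$, $\eta$.

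Otherwise $\nu_L(z^d-bw^d)=-e$. If $d\nmid e$, this valuation is congruent to $0$ or to $e$ modulo $d$. So again $d\mid2e$ in all cases, and $n\mid e$.
Thus $B$ is unramified on $G_L$, and the sum vanishes by (S1).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{local}]
The case $v=\pc$ is contained in Lemma~\ref{split}.
For $v\neq\pc$, Lemmas~\ref{split}, \ref{good} and \ref{ramified}, together with (S2), give
\[
I_L(P)=[L:F_v]\,(\psi_v,a^2bc)_{F_v}.
\]
If $v\in S$ then $c\in F_v^{*d}$, and if $v\notin S$ then $\psi_v=0$. This gives the stated values.
\end{proof}

\end{document}
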